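\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,latexsym}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\def\pp{{\mathbb P}}
\def\AA{{\mathbb A}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\uu{{\bf u}}
\def\bt{{\bf t}}
\def\XX{{\bf X}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fa{{\mathfrak a}}

\begin{document}
\begin{center}
{\Large\sc Symbolic powers of codimension two perfect primes\\[3pt] and of plane points}
\footnotetext{AMS Mathematics Subject Classification. Primary 13A15, 13A30, 13H05; Secondary 13B22, 13C40, 14H20, 14N20.}
\end{center}
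\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We answer in the negative Huneke's question whether $P^{(3)}\subset P^2$ for every height two prime $P$ of a three-dimensional regular local ring. The counterexample is a prime of $\CC[[x,y,z]]$.
More generally, over any field we determine the least $r$ such that $P^{(r)}\subset P^s$ for all height two primes of $k[[x,y,z]]$. It is $2s$, unless $s=1$ or $s$ is a power of the characteristic, when it is $2s-1$.
Thus in codimension two the theorem of Ein--Lazarsfeld--Smith and Hochster--Huneke is optimal for every $s\geq 2$ in characteristic zero. This remains true for reduced plane points.
In arbitrary height $h$ we construct irreducible curve germs with $P^{(hs-\lceil h/2\rceil)}\not\subset P^s$, and deduce that the containment conjectured by Harbourne holds for all primes only when the Frobenius map forces it.
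\end{abstract}

\section*{Introduction}

Two basic classes of codimension two perfect ideals in three variables are the ideals of reduced points in the plane and the ideals of curve germs in three-space. Lira, Oliveira, Ramos and Simis \cite{LORS} study such ideals through their Hilbert--Burch matrices, with an emphasis on the Rees algebra, that is, on the ordinary powers $I^s$. The geometry of the points, or of the curve, is instead recorded by the symbolic powers $I^{(r)}$, which consist of the functions vanishing to order $r$. This work is about the comparison between the two.

Let $I$ be a radical ideal of pure height $h$ in a regular ring containing a field. Ein, Lazarsfeld and Smith \cite{ELS} and Hochster and Huneke \cite{HH} proved that $I^{(hs)}\subset I^s$ for every $s$. In particular $I^{(4)}\subset I^2$ in height two. Huneke asked whether
\begin{equation}\label{Huneke}
P^{(3)}\subset P^2
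\end{equation}
for every height two prime $P$ of a regular local ring of dimension three (see \cite{Hun}, \cite{Gri}). Harbourne later conjectured that in general
\begin{equation}\label{Harbourne}
I^{(hs-h+1)}\subset I^s
\end{equation}
(see \cite[Section 8.4]{Primer}, \cite{HaHu}). In characteristic $p>0$ this holds when $s$ is a power of $p$.

For radical ideals (\ref{Harbourne}) is false. Dumnicki, Szemberg and Tutaj-Gasi\'nska \cite{DST} found twelve points of the complex plane with $I^{(3)}\not\subset I^2$. Harbourne and Seceleanu \cite{HaSe} gave further examples, including some with larger $s$ and $h$ in positive characteristic. Seceleanu \cite{Sec} showed how to read the failure of $I^{(3)}\subset I^2$ from a $3\times 2$ Hilbert--Burch matrix. Bocci and Harbourne \cite{BoHa} proved that the slope $h$ cannot be lowered. On the positive side, Grifo \cite{Gri} proved (\ref{Huneke}) for space monomial curves in characteristic other than $3$, and Grifo and Huneke \cite{GrHu} proved (\ref{Harbourne}) for ideals defining $F$-pure rings. See \cite{BHM} for recent work on (\ref{Harbourne}) for $s\gg 0$.

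The counterexamples just quoted are unions of lines through the origin, and so are analytically reducible. We know of no earlier prime of $\CC[[x,y,z]]$ violating (\ref{Huneke}), nor of a published failure of (\ref{Harbourne}) in characteristic zero with $s\geq 3$.

Our main theorem provides both. Given a field $k$ and integers $h,S\geq 2$, it produces a prime $P$ of height $h$ in a power series ring in $h+1$ variables over $k$ such that
$$
P^{(hs-\lceil h/2\rceil)}\not\subset \overline{P^s}
$$
for every $2\leq s\leq S$ that is not a power of the characteristic. The bar denotes integral closure. For $h=2$ this reads $P^{(2s-1)}\not\subset \overline{P^s}$, which settles the uniform containment problem in codimension two. For $h=3$ it contradicts (\ref{Harbourne}), and for $h\geq 4$ it contradicts even weaker containments. For $h\geq 3$ and such $s$ we do not determine the optimal exponent.

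The sections are arranged as follows. Section~\ref{prelims} fixes the notation.

Section~\ref{CI} deals only with Artinian complete intersections $J$ and a coordinate $w$. We write $\nu_r$ for the least exponent with $w^{\nu_r}\in J^r$, and we look for pairs with $\nu_r<s\nu_1$. For two general binary forms of degree $a$ one has $\nu_r=(r+1)a-1$, so the inequality $\nu_{2s-1}<s\nu_1$ fails only by an amount that does not depend on $a$. We close this gap by making finitely many coefficients of the negative powers of a sparse polynomial vanish. A tensor product then takes care of higher heights.

In Section~\ref{curves} we turn such a pair into a curve. We perturb the generators of $J$ by high powers of a new variable $z$ and substitute $w=yz$. The resulting curve has contact $\nu_1$ with the $y$-axis, while some hypersurface of multiplicity at least $r$ along the curve has contact only $\nu_r$ with that axis. A suitable perturbation makes the curve a single branch. The idea of reaching a prime by a perturbation of high order goes back at least to Roberts \cite{Rob}, whose prime is however analytically reducible. The section ends with an explicit counterexample to (\ref{Huneke}) that can be checked by hand.

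Section~\ref{points} uses a homogeneous perturbation to obtain the same non-containments for reduced points in $\pp^h$ in characteristic zero.

The principal statements are Theorem~\ref{main}, Corollary~\ref{codim2}, Corollary~\ref{iff} and Theorem~\ref{main-points}.

\section{Notation}\label{prelims}

Throughout, $k$ is a field and $p$ is its {\em characteristic exponent}: $p=1$ if ${\rm char}\,k=0$, and $p={\rm char}\,k$ otherwise. The powers of $p$ include $p^0=1$. In characteristic zero, therefore, no integer $s\geq 2$ is a power of $p$.

For a radical ideal $I$ of a Noetherian ring $R$, the symbolic power $I^{(r)}$ is the set of elements lying in $I^rR_{\fp}$ for every minimal prime $\fp$ of $I$. We use two elementary facts.
\begin{enumerate}
\item[$\bullet$] If $z$ is regular on $R/I$ and $z^ng\in I^r$, then $g\in I^{(r)}$.
\item[$\bullet$] If a homomorphism $R\to k[[y]]$ maps $I$ into $(y^{\kappa})$, then it maps $\overline{I^s}$ into $(y^{s\kappa})$, since the latter ideal is integrally closed.
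\end{enumerate}

The known positive results are quoted only in order to state that ours are sharp.

\begin{Theorem}\label{known}
Let $R$ be a regular ring containing $k$, and let $I\subset R$ be a radical ideal all of whose minimal primes have height $h$.
\begin{enumerate}
\item[{\rm (a)}] {\rm (\cite{ELS}, \cite{HH})} $I^{(hs)}\subset I^s$ for every $s\geq 1$.
\item[{\rm (b)}] {\rm (\cite{HH}, \cite[Section 8.4]{Primer})} If $s$ is a power of $p$, then $I^{(hs-h+1)}\subset I^s$.
\end{enumerate}
\end{Theorem}

We recall the reason for (b) when $s>1$. The Frobenius map is flat, so $I^{[s]}$ has the same associated primes as $I$. At each of them $I$ is generated by $h$ elements, and so its power of exponent $h(s-1)+1$ lies in $I^{[s]}\subset I^s$.

For $h,s\geq 2$ set
\begin{equation}\label{rhs}
r(h,s)=\begin{cases}
hs-\lceil h/2\rceil & \mbox{if $s$ is not a power of $p$},\\
hs-h & \mbox{if $s$ is a power of $p$}.
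\end{cases}
\end{equation}
Thus $r(2,s)$ equals $2s-1$ in the first case and $2s-2$ in the second.

Our constructions start from the following objects.

\begin{Definition}\label{marked}\rm
A {\em marked complete intersection} of height $h$ is a pair $(J,w)$, where $J=(G_1,\ldots,G_h)$ is an ideal of $k[\uu]=k[u_1,\ldots,u_h]$ and $w\in k[\uu]$, subject to these conditions:
\begin{enumerate}
\item[(i)] $G_i\equiv u_i^{n_i} \pmod{(u_{i+1},\ldots,u_h)}$ for some $n_i\geq 1$; in particular $G_h=u_h^{n_h}$.
\item[(ii)] $k[\uu]=k[\bt,w]$, where $\bt$ is a list of $h-1$ of the variables $u_i$.
\item[(iii)] The variables $u_i$ can be given positive degrees for which $w,G_1,\ldots,G_h$ are homogeneous.
\end{enumerate}
We set $\nu_r=\min\{n\,:\,w^n\in J^r\}$.
\end{Definition}

By (i), the ideal $J$ is $(\uu)$-primary, so $\nu_r$ is finite and $\nu_1\leq\nu_2\leq\cdots$. Filtering by the powers of $u_h$ and using induction on $h$ gives
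\begin{equation}\label{length}
\dim_k k[\uu]/J\leq n_1\cdots n_h .
\end{equation}
The numbers $\nu_r$ do not change when the ground field is extended.

\section{Powers of a coordinate modulo a complete intersection}\label{CI}

In this section $k$ is a prime field. The goal is a marked complete intersection with $\nu_{r(h,s)}<s\nu_1$ for any prescribed finite set of values of $s$.

\subsection{Coefficients of negative powers}

For $f\in k[U]$ with $f(0)=1$ and $e\geq 1$, write
$$f^{-e}=\sum_{n\geq 0}\gamma_e(n)U^n\in k[[U]].$$

\begin{Lemma}\label{sparse}
For every $M\geq 1$ there are an integer $A\geq 1$ and a polynomial $f\in k[U]$, with $f(0)=1$ and $\deg f\leq A$, such that for all $1\leq d,e\leq M$
$$\gamma_e(dA)\neq 0\quad\Longleftrightarrow\quad d=e \mbox{ and $d$ is a power of $p$}.$$
\end{Lemma}

\begin{proof}
Let $\lambda=(d_\lambda,m_\lambda)$ run through the pairs of integers with $1\leq d_\lambda\leq M$ and $M\leq m_\lambda\leq 2M$. Choose real numbers $\xi_\lambda$ with
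$$\frac{d_\lambda-1}{m_\lambda}<\xi_\lambda<\frac{d_\lambda}{m_\lambda}$$
such that $1$ and the $\xi_\lambda$ are linearly independent over $\QQ$. Both $\xi_\lambda$ and $d_\lambda-m_\lambda\xi_\lambda$ lie strictly between $0$ and $1$. For a positive integer $A$ set
$$n_\lambda=\lfloor A\xi_\lambda\rfloor,\qquad n'_\lambda=d_\lambda A-m_\lambda n_\lambda .$$
There is $\theta>0$ such that all these integers lie in $[\theta A,A]$ for every large $A$.

\medskip

{\sc Claim.} If $A$ is large enough and
$$\sum_\lambda (i_\lambda n_\lambda+j_\lambda n'_\lambda)=dA$$
with integers $i_\lambda,j_\lambda\geq 0$ and $1\leq d\leq M$, then $i_\lambda=m_\lambda j_\lambda$ for every $\lambda$, and $\sum_\lambda d_\lambda j_\lambda=d$.

\medskip

Indeed, $\sum(i_\lambda+j_\lambda)\leq M/\theta$, so the vector $(i,j)$ belongs to a finite set that does not depend on $A$. The equation can be rewritten as
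$$\sum_\lambda(i_\lambda-m_\lambda j_\lambda)\frac{n_\lambda}{A}=d-\sum_\lambda d_\lambda j_\lambda .$$
Fix $(i,j)$ with some $i_\lambda\neq m_\lambda j_\lambda$. As $A\to\infty$ the left side tends to an irrational number, so it is not an integer for large $A$. This proves the claim.

Fix a large $A$ prime to $p$, and put
$$f=1-\sum_\lambda\big(U^{n_\lambda}+c_\lambda U^{n'_\lambda}\big),$$
with $c_\lambda\in k$ to be chosen. We expand $f^{-e}$ by means of the following identity, whose coefficients are integers:
$$\Big(1-\sum_l X_l\Big)^{-e}=\sum_{\alpha}\frac{(e+|\alpha|-1)!}{(e-1)!\,\alpha!}\,X^{\alpha}.$$
By the claim, a contribution to $\gamma_e(dA)$ either involves only indices with $d_\lambda<d$, or involves a single index $\lambda=(d,m)$, with $j_\lambda=1$ and $i_\lambda=m$. Therefore
\begin{equation}\label{triangular}
\gamma_e(dA)=e\sum_{m=M}^{2M}\binom{e+m}{e}c_{(d,m)}+\Phi_{d,e},
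\end{equation}
where $\Phi_{d,e}$ is a polynomial in the $c_\lambda$ with $d_\lambda<d$.

The matrix with entries $\binom{e+m}{e}$, for $0\leq e\leq M$ and $M\leq m\leq 2M$, has determinant $1$. To see this, replace the column of index $M+j$ by the $j$th forward difference of the columns at $m=M$. The new entries are $\binom{e+M}{e-j}$, and they form a unitriangular matrix. Hence the rows are linearly independent over $k$. By (\ref{triangular}) and induction on $d$, we can choose the $c_\lambda$ so that, for all $d\leq M$ and all $e\leq M$ that are nonzero in $k$,
$$\gamma_e(dA)=\begin{cases}1&\mbox{if } d=e=1,\\ 0&\mbox{otherwise.}\end{cases}$$
This ends the proof in characteristic zero.

If $p>1$, write $e=p^je'$ with $p\nmid e'$. Since $k$ is the prime field, $f(U)^{-e}=f(U^{p^j})^{-e'}$. As $A$ is prime to $p$, the coefficient $\gamma_e(dA)$ vanishes unless $p^j\mid d$. In that case it equals $\gamma_{e'}((d/p^j)A)$, which is nonzero exactly when $d=p^j$ and $e'=1$.
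\end{proof}

\subsection{Two variables}

Let $F\in k[x,w]$ be monic in $w$ of positive degree. It is a unit in the ring $k[x]((w^{-1}))$ of Laurent series in $w^{-1}$. For $\varphi$ in this ring, let $\{\varphi\}$ be the sum of its terms having a negative exponent of $w$.

\begin{Lemma}\label{membership}
Let $J=(F,x^a)$ and $n\geq 0$.
\begin{enumerate}
\item[{\rm (a)}] $w^n\in J$ if and only if $x^a$ divides $\{w^n/F\}$.
\item[{\rm (b)}] If $x^{(r+1-e)a}$ divides $\{w^n/F^e\}$ for $e=1,\ldots,r$, then $w^n\in J^r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $w^n=\sum_{j\geq 0}\rho_jF^j$ with $\deg_w\rho_j<\deg_wF$. Then
$$\{w^n/F^e\}=F^{-e}\sum_{j<e}\rho_jF^j .$$
Expansions of this kind are unique over $k[x]/(x^c)$ as well. So $x^c$ divides $\{w^n/F^e\}$ if and only if it divides $\rho_0,\ldots,\rho_{e-1}$. Item (a) follows, because $w^n\in J$ means that $x^a\mid\rho_0$. Under the hypothesis of (b), $x^{(r-j)a}$ divides $\rho_j$ for every $j<r$, so each term $\rho_jF^j$ lies in $J^r$.
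\end{proof}

\begin{Proposition}\label{two}
Given $S\geq 2$, set $q=2S$ and take $A$ and $f$ as in {\rm Lemma~\ref{sparse}} with $M=2S$. Let
$$a=qA+1,\qquad F=w^Af(x^q/w),\qquad J=(F,x^a)\subset k[x,w].$$
Then $(J,w)$ is a marked complete intersection with $\nu_1=2A$, and
$$w^{2sA-1}\in J^{r(2,s)}\qquad\mbox{for } 2\leq s\leq S.$$
\end{Proposition}

\begin{proof}
Since $\deg f\leq A$, $F$ is a polynomial. It is monic in $w$ and congruent to $w^A$ modulo $x$. It is homogeneous for $\deg x=1$ and $\deg w=q$. So Definition~\ref{marked} holds with $(u_1,u_2)=(w,x)$.

We have $F^{-e}=\sum_n\gamma_e(n)x^{qn}w^{-eA-n}$. Thus, for $1\leq e\leq 2s-1$ and $d=2s-e$,
\begin{equation}\label{polar}
\{w^{2sA-1}/F^e\}=\sum_{n\geq dA}\gamma_e(n)\,x^{qn}w^{dA-1-n}.
\end{equation}
Take first $s=e=1$. The series contains the nonzero term $\gamma_1(A)x^{a-1}w^{-1}$, so $w^{2A-1}\notin J$. On the other hand $\{w^{2A}/F\}$ is divisible by $x^{q(A+1)}$, so $w^{2A}\in J$. Hence $\nu_1=2A$.

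Now let $2\leq s\leq S$, so that $d,e<q=M$. The series (\ref{polar}) is always divisible by $x^{qdA}$, and $qdA\geq (d-1)a$. Lemma~\ref{membership}(b) gives $w^{2sA-1}\in J^{2s-2}$.

Suppose that $s$ is not a power of $p$. The equality $d=e$ would force $d=s$, so Lemma~\ref{sparse} gives $\gamma_e(dA)=0$. Then (\ref{polar}) is divisible by $x^{q(dA+1)}$, and
$$q(dA+1)=da+q-d\geq da .$$
Lemma~\ref{membership}(b) now gives $w^{2sA-1}\in J^{2s-1}$.
\end{proof}

\subsection{Any number of variables}

\begin{Proposition}\label{any}
For all $h,S\geq 2$ there is a marked complete intersection of height $h$ over $k$ such that
$$\nu_{r(h,s)}<s\,\nu_1\qquad\mbox{for } 2\leq s\leq S.$$
\end{Proposition}

\begin{proof}
For $h=2$ this is Proposition~\ref{two}, whose notation we keep. Let $h=2m+\epsilon\geq 3$ with $\epsilon\in\{0,1\}$. Fix an integer $N>(h+1)Sa$ and set $\kappa=2AN$.

Take variables $w_i,x_i$ for $1\leq i\leq m$, and one more variable $w_0$ if $\epsilon=1$. Define
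$$J_i=\big(F(x_i,w_i^N),\,x_i^a\big)\quad(1\leq i\leq m),\qquad J_0=(w_0^{\kappa})\quad(\mbox{if }\epsilon=1).$$
Let $J$ be the sum of these ideals, let $\pi$ be the product of all the $w_i$, and put
$$w=x_1+\pi .$$

Condition (i) of Definition~\ref{marked} holds if the $w_i$ are listed before the $x_i$. Condition (ii) holds with $\bt$ the list of all variables other than $x_1$. For (iii), let $\ell=m+\epsilon\geq 2$ be the number of factors of $\pi$, and set
$$\deg w_i=q\delta_i,\quad \deg x_i=N\delta_i,\quad\mbox{where}\quad \delta_1=q(\ell-1),\quad \delta_i=N-q\ \ (i\neq 1).$$
The generators of $J$ are then homogeneous, and $\deg\pi=qN(\ell-1)=\deg x_1$.

The ring $k[x_i,w_i]$ is free over $k[x_i,w_i^N]$, with basis $1,w_i,\ldots,w_i^{N-1}$. So Proposition~\ref{two} gives, for $i\geq 1$,
$$w_i^{\kappa-1}=w_i^{N-1}(w_i^N)^{2A-1}\notin J_i,\qquad w_i^{s\kappa-N}\in J_i^{r(2,s)}.$$
Clearly also $w_0^{\kappa-1}\notin J_0$ and $w_0^{s\kappa-N}\in J_0^{s-1}$. The quotient by $J$ is the tensor product over $k$ of the quotients by the $J_i$. Writing $r=r(h,s)=m\,r(2,s)+\epsilon(s-1)$, we get
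$$\pi^{\kappa-1}\notin J,\qquad \pi^{s\kappa-N}\in J^r .$$

It remains to pass from $\pi$ to $w$. If $w^j\in J$, then $\pi^{j+a-1}\in(w^j,x_1^a)\subset J$. Hence $\nu_1>\kappa-a$. Similarly
$$w^{s\kappa-N+ra}\in(\pi^{s\kappa-N},x_1^{ra})\subset J^r.$$
Since $N>(r+s)a$, it follows that $\nu_r\leq s\kappa-N+ra<s(\kappa-a)<s\nu_1$.
\end{proof}

\section{From complete intersections to irreducible curves}\label{curves}

From now on $k$ is an arbitrary field.

\subsection{Contact with an axis}

Let $(J,w)$ be a marked complete intersection of height $h$, and let $C=k[\uu]/J$. Take a new variable $z$, an integer $K\geq 1$ and polynomials $\varepsilon_1,\ldots,\varepsilon_h\in z^Kk[\uu,z]$. Set
$$J'=(G_1-\varepsilon_1,\ldots,G_h-\varepsilon_h),\qquad T=k[[\bt,w,z]],\qquad B=T/J'T .$$
Then $B/zB=C$ is Artinian. So $z,G_1-\varepsilon_1,\ldots,G_h-\varepsilon_h$ is a regular sequence in $T$. Hence $B$ has dimension one, $z$ is regular on $B$, and $B$ is a free $k[[z]]$-module of rank $\dim_kC$.

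Embed $T$ in $R=k[[\bt,y,z]]$ by the substitution $w=yz$, and define
$$I=J'R:z^{\infty}.$$

\begin{Proposition}\label{transfer}
Let $r\geq 1$ and suppose that $K>\nu_r$. Then$:$
\begin{enumerate}
\item[{\rm (a)}] $R/I$ is isomorphic to the subring $B[w/z]$ of $B[z^{-1}]$, which is finite over $B$.
\item[{\rm (b)}] $I\subset(\bt,z,y^{\nu_1})$.
\item[{\rm (c)}] There is a polynomial $g\equiv y^{\nu_r}\pmod z$ such that $z^{\nu_r}g\in (J'k[\bt,y,z])^r$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Write $\kappa=\nu_1$, so that $\kappa<K$. Since $w^{\kappa}\in J$, there is $\eta\in k[\uu,z]$ with
\begin{equation}\label{integral}
w^{\kappa}-z^K\eta\in J'.
\end{equation}

(a) By (\ref{integral}) we have $(w/z)^{\kappa}\in zB$. So $B'=B[w/z]$ is finite over $B$, and $\bt,z,w/z$ lie in its Jacobson radical. Sending $y$ to $w/z$ therefore defines a homomorphism $\phi:R\to B'$. It extends the map $T\to B$, hence is surjective. Its kernel contains $I$, because $z$ is regular on $B'$.

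Dividing (\ref{integral}) by $z^{\kappa}$ in $R$ gives $y^{\kappa}-z^{K-\kappa}\eta\in I$. So $R/(I+(\bt,z))$ is spanned by $1,y,\ldots,y^{\kappa-1}$. By completeness, these elements generate $R/I$ over $k[[\bt,z]]$, and a fortiori over $T$.

If $\sum_{i<\kappa}c_iy^i$ lies in $\ker\phi$, with $c_i\in T$, then multiplying by $z^{\kappa-1}$ gives
\begin{equation}\label{clear}
\sum_{i<\kappa}c_iw^iz^{\kappa-1-i}\in J'T .
\end{equation}
Hence $\sum_{i<\kappa}c_iy^i\in I$, and $\ker\phi=I$.

(b) Suppose not. Then $y^j\in I+(\bt,z)$ for some $j<\kappa$. As $R/I=\sum_{i<\kappa}Ty^i$, there is a relation $\sum_{i<\kappa}c_iy^i\in I$ with $c_i\in T$ and $c_j\in 1+(\bt,z)T$. Then (\ref{clear}) holds.

Read (\ref{clear}) in $B/z^KB=C[z]/(z^K)$, and take the coefficient of $z^{\kappa-1-j}$. The terms with $i<j$ contribute nothing. The term $i=j$ contributes a unit multiple of $w^j$. The terms with $i>j$ contribute multiples of $w^{j+1}$. Since $C$ is local and $w$ is not a unit, we get $w^j=0$ in $C$. This contradicts $j<\nu_1$.

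(c) Write $w^{\nu_r}=\sum_{|\alpha|=r}q_\alpha G^{\alpha}$ with $q_\alpha\in k[\uu]$, and set
$$\Gamma=\sum_{|\alpha|=r}q_\alpha (G-\varepsilon)^{\alpha}\in J'^{\,r}.$$
Then $\Gamma\equiv w^{\nu_r}\pmod{z^K}$. Since $K>\nu_r$, the substitution $w=yz$ gives $\Gamma=z^{\nu_r}g$ with $g\equiv y^{\nu_r}\pmod z$.
\end{proof}

\subsection{Reaching a single branch}

Condition (i) of Definition~\ref{marked} allows us to perturb $J$ in a totally ramified way.

\begin{Proposition}\label{branch}
Let $n=n_1\cdots n_h$, and let $L>2n$ be a multiple of $n$. Set $u_0=z$ and
$$\varepsilon_i=z^{L^i}u_{i-1}\qquad(1\leq i\leq h).$$
Then $B$ is a domain.
\end{Proposition}

\begin{proof}
Let $\fq\subset B$ be a prime with $\dim B/\fq=1$. The fraction field $E$ of $B/\fq$ is a finite extension of $k((z))$. Let $v$ be the valuation of $E$ extending the $z$-adic one, with $v(z)=1$. It is nonnegative on $B/\fq$, where we have
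\begin{equation}\label{Eis}
u_i^{n_i}\equiv z^{L^i}u_{i-1}\pmod{(u_{i+1},\ldots,u_h)}.
\end{equation}

We first show by descending induction that $v(u_i)\geq L^i/n$ for $1\leq i\leq h$. If this holds for all $j>i$, then
\begin{equation}\label{small}
v(u_j)\geq L^{i+1}/n>2L^i\qquad\mbox{for all } j>i.
\end{equation}
So (\ref{Eis}) gives $n_iv(u_i)\geq L^i$, as wanted. In particular (\ref{small}) holds for every $i$.

We next show by ascending induction that
$$n_iv(u_i)=L^i+v(u_{i-1})\leq 2L^i .$$
Indeed, $v(u_{i-1})\leq 2L^{i-1}\leq L^i$, by induction or because $v(u_0)=1$. So the right side of (\ref{Eis}) has value at most $2L^i$. By (\ref{small}), the terms neglected in (\ref{Eis}) have larger value, and the equality follows.

Consequently
$$n\,v(u_h)=1+\sum_{i=1}^h n_1\cdots n_{i-1}L^i\equiv 1\pmod n .$$
Thus the ramification index of $E$ over $k((z))$ is at least $n$, and $B/\fq$ has rank at least $n$ over $k[[z]]$. By (\ref{length}), $B$ is free of rank at most $n$. Hence $\fq$ is torsion-free of rank zero, that is, $\fq=0$.
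\end{proof}

\subsection{The main theorem}

Recall that $r(h,s)$ was defined in (\ref{rhs}).

\begin{Theorem}\label{main}
Let $h,S\geq 2$, and let $R$ be a regular local ring containing a field, with $\dim R>h$. There is a prime ideal $P\subset R$ of height $h$, which remains prime in the completion of $R$, such that
$$P^{(r(h,s))}\not\subset\overline{P^s}\qquad\mbox{for every } 2\leq s\leq S .$$
\end{Theorem}

\begin{proof}
Assume first that $R=k[[\bt,y,z]]$ has dimension $h+1$. Take $(J,w)$ as in Proposition~\ref{any}, with coefficients in the prime field. Perturb it as in Proposition~\ref{branch}, with $L>\nu_{hS}$. Then Proposition~\ref{transfer} applies with $K=L$ and any $r\leq hS$. Put $P=J'R:z^{\infty}$.

By Propositions~\ref{transfer}(a) and~\ref{branch}, $R/P$ is a one-dimensional domain. So $P$ is a prime of height $h$, and $z\notin P$.

Fix $s$ and let $r=r(h,s)$. The polynomial $g$ of Proposition~\ref{transfer}(c) satisfies $z^{\nu_r}g\in P^r$, so $g\in P^{(r)}$. Now restrict to the $y$-axis, that is, apply the map $R\to k[[y]]$ that kills $\bt$ and $z$. By Proposition~\ref{transfer}(b), it sends $\overline{P^s}$ into $(y^{s\nu_1})$. It sends $g$ to $y^{\nu_r}$, and $\nu_r<s\nu_1$. Therefore $g\notin\overline{P^s}$.

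In the general case, let $\bt,y,z$ be part of a regular system of parameters of $R$. The generators of $J'$ and the polynomial $g$ can be taken with coefficients in the prime field, so they define elements of $R$. Put $P=J'R:z^{\infty}$ again. The completion $\widehat R$ is a power series ring over a ring $k[[\bt,y,z]]$ as above, and saturation commutes with flat extension. So $P\widehat R$ is the extension of the prime just constructed, and it is prime of height $h$. Hence so is $P$. As before $g\in P^{(r)}$, and restriction to the $y$-axis shows that $g\notin\overline{P^s}$.
\end{proof}

In codimension two this gives a complete answer.

\begin{Corollary}\label{codim2}
Let $R$ be a regular local ring of dimension at least three containing a field of characteristic exponent $p$, and let $s\geq 2$. The least $r$ such that $P^{(r)}\subset P^s$ for every height two prime $P\subset R$ is
$$\begin{cases} 2s&\mbox{if $s$ is not a power of $p$},\\ 2s-1&\mbox{if $s$ is a power of $p$}.\end{cases}$$
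In particular, {\rm (\ref{Huneke})} holds for all height two primes of $k[[x,y,z]]$ if and only if ${\rm char}\,k=2$.
\end{Corollary}

\begin{proof}
The stated number is $r(2,s)+1$. Apply Theorem~\ref{known} and Theorem~\ref{main}.
\end{proof}

\begin{Corollary}\label{iff}
Let $h\geq 2$, and let $R$ be a regular local ring of dimension greater than $h$ containing a field of characteristic exponent $p$. For $s\geq 1$ the following are equivalent$:$
\begin{enumerate}
\item[{\rm (a)}] $P^{(hs-h+1)}\subset P^s$ for every prime $P\subset R$ of height $h$.
\item[{\rm (b)}] $P^{(hs-h+1)}\subset \overline{P^s}$ for every prime $P\subset R$ of height $h$.
\item[{\rm (c)}] $s$ is a power of $p$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Theorem~\ref{known}(b) gives (c) $\Rightarrow$ (a), and (a) $\Rightarrow$ (b) is clear. If $s$ is not a power of $p$, then $r(h,s)\geq hs-h+1$, because $\lceil h/2\rceil\leq h-1$. So Theorem~\ref{main} gives (b) $\Rightarrow$ (c).
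\end{proof}

\begin{Remark}\rm
A single prime works in Theorem~\ref{main} for all $s\leq S$. So in the stable form of (\ref{Harbourne}), which asks for the containment when $s\geq s_0$ (\cite{Gri}, \cite{BHM}), the threshold $s_0$ cannot depend on the ring alone. This is so even for primes of $\CC[[x,y,z]]$. The theorem also shows that, for fixed $s$ not a power of $p$, no containment $P^{(hs-h+c)}\subset P^s$ holds with $c$ independent of $h$.
\end{Remark}

\subsection{An explicit space curve}

Lemma~\ref{sparse} is wasteful. For $s=2$ a polynomial of degree three is enough.

\begin{Example}\label{explicit}\rm
Let $\alpha\in\CC$ be a root of $12\alpha^3-54\alpha^2-150\alpha-79$, and let $\beta=-4\alpha-10/3$. Consider the ideal of $\CC[[x,y,z]]$
$$P=\big(x^{10}-yz^{27},\ \ y^7z^6-x^3y^5z^4-\alpha x^6y^3z^2-\beta x^9y-z^{26}\big):z^{\infty}.$$
Then $P$ is a prime of height two and $P^{(3)}\not\subset P^2$.
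\end{Example}

To check this, let $f=1-U-\alpha U^2-\beta U^3$. Direct expansion gives
\begin{align*}
\gamma_1(3)&=\beta+2\alpha+1=-2\alpha-7/3,\\
\gamma_3(3)&=3\beta+12\alpha+10=0,\\
\gamma_2(6)&=3\beta^2+24\alpha\beta+4\alpha^3+20\beta+30\alpha^2+30\alpha+7\\
&=4\alpha^3-18\alpha^2-50\alpha-79/3=0 .
\end{align*}
Here $\gamma_1(3)\neq 0$, since $-7/6$ is not a root of the cubic. Set
$$F=w^7f(x^3/w^2)=w^7-x^3w^5-\alpha x^6w^3-\beta x^9w,\qquad J=(F,x^{10}).$$
Then $(J,w)$ is a marked complete intersection, with $\deg x=2$ and $\deg w=3$. Moreover $F^{-e}=\sum_n\gamma_e(n)x^{3n}w^{-7e-2n}$.

The series $\{w^{12}/F\}$ contains the term $\gamma_1(3)x^9w^{-1}$, so $\nu_1\geq 13$ by Lemma~\ref{membership}(a), whose proof is valid over any field. For $e=1,2,3$, the series $\{w^{25}/F^e\}$ consists of the terms with $n\geq 10$, $n\geq 6$ and $n\geq 3$ respectively. As $\gamma_2(6)=\gamma_3(3)=0$, these series are divisible by $x^{30}$, $x^{21}$ and $x^{12}$. So $\nu_3\leq 25$ by Lemma~\ref{membership}(b).

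The ideal $P$ is $J'R:z^{\infty}$ for $J'=(F-z^{27},\,x^{10}-z^{26}w)$, and Proposition~\ref{transfer} applies with $K=26$. It remains to see that $B$ is a domain. Let $v$ be as in the proof of Proposition~\ref{branch}, so that $10v(x)=26+v(w)$. If $3v(x)\leq 2v(w)$, then $v(x)>3$ and every term of $F$ has value greater than $31$. This is impossible, since $F=z^{27}$. Hence $w^7$ is the only term of $F$ of least value, and
$$v(w)=27/7,\qquad v(x)=209/70 .$$
The ramification index is thus at least $70$, which is the rank of $B$, and $B$ is a domain.

In conclusion, $P$ is prime and $P^2\subset(x,z,y^{26})$, whereas $P^{(3)}$ contains an element congruent to $y^{25}$ modulo $z$.

\section{Reduced points}\label{points}

\subsection{A homogeneous perturbation}

We now use condition (iii) of Definition~\ref{marked}. The passage from a weighted to a standard grading is by a flat substitution. The behavior of containments under such substitutions was studied by Akesseh \cite{Ake}.

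\begin{Theorem}\label{main-points}
Let $k$ be an algebraically closed field of characteristic zero, and let $h,S\geq 2$. There is a finite set of distinct points of $\pp^h_k$ whose homogeneous ideal $\fa$ satisfies
$$\fa^{(hs-\lceil h/2\rceil)}\not\subset\overline{\fa^s}\qquad\mbox{for every } 2\leq s\leq S .$$
In particular, for each $s\geq 2$ the least $r$ such that $\fa^{(r)}\subset\fa^s$ for all ideals of reduced plane points is $2s$.
\end{Theorem}

\begin{proof}
Take $(J,w)$ as in Proposition~\ref{any}. After multiplying all degrees by a positive integer, we may assume that $\deg w\geq 2$ and that $D_i:=\deg G_i>\nu_{hS}$ for every $i$. Grade $k[\bt,y,z]$ by keeping the degrees of the $t_j$ and setting
$$\deg z=1,\qquad \deg y=\delta:=\deg w-1 .$$
The substitution $w=yz$ then preserves degrees. Let $k[\XX,Y,Z]$ be a standard graded polynomial ring in $h+1$ variables, and consider the graded homomorphism
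$$\psi:k[\bt,y,z]\to k[\XX,Y,Z],\qquad t_j\mapsto X_j^{\deg t_j},\quad y\mapsto Y^{\delta},\quad z\mapsto Z .$$
It makes the target a free module over the source.

Let $H_i=\psi(G_i(\bt,yz))$, a form of degree $D_i$. The polynomials $H_i(\XX,Y,1)$ define a map $\AA^h\to\AA^h$. It is finite, being a coordinatewise power map followed by the map given by the homogeneous system of parameters $G_1,\ldots,G_h$. In characteristic zero its fiber $\Sigma$ over a general point $(c_1,\ldots,c_h)$ is reduced. We regard $\Sigma$ as a subset of the chart $Z\neq 0$ of $\pp^h$. Its homogeneous ideal is
$$\fa=(H_1-c_1Z^{D_1},\ldots,H_h-c_hZ^{D_h}):Z^{\infty}.$$

Apply Proposition~\ref{transfer} with $\varepsilon_i=c_iz^{D_i}$ and $K=\min_iD_i$. The ideal $I_0=J'k[\bt,y,z]:z^{\infty}$ is contained in $I$, hence in $(\bt,z,y^{\nu_1})$. By flatness, $\fa$ is generated by $\psi(I_0)$. So
$$\fa\subset(\XX,Z,Y^{\delta\nu_1}).$$
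Let $r=r(h,s)$, and let $g$ be given by Proposition~\ref{transfer}(c). Then $Z^{\nu_r}\psi(g)\in\fa^r$, and $Z$ is regular modulo $\fa$. So $\psi(g)\in\fa^{(r)}$. Finally $\psi(g)\equiv Y^{\delta\nu_r}\pmod Z$ and $\nu_r<s\nu_1$, so restriction to the $Y$-axis shows that $\psi(g)\notin\overline{\fa^s}$.

The last assertion follows from the case $h=2$ and Theorem~\ref{known}(a).
\end{proof}

\subsection{What remains}

When $s\geq 2$ is a power of $p$, Theorems~\ref{known} and~\ref{main} show that the optimal exponent for primes of height $h$ is exactly $hs-h+1$. For the other values of $s$ they place it between $hs-\lceil h/2\rceil+1$ and $hs$, and these bounds agree only for $h=2$.

\begin{Question}\rm
Let $h\geq 3$, and suppose that $s$ is not a power of $p$. What is the least $r$ such that $P^{(r)}\subset P^s$ for all primes of height $h$? In particular, is there a height three prime in a regular local ring of characteristic zero with $P^{(5)}\not\subset P^2$?
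\end{Question}

The height two primes of $k[[x,y,z]]$ constructed above are perfect, but our method does not control the size of their Hilbert--Burch matrices. The twelve points of \cite{DST} are defined by a $3\times 2$ matrix, the smallest case considered in \cite{LORS}.

\begin{Question}\rm
Is there a $3\times 2$ matrix over $\CC[[x,y,z]]$ whose maximal minors generate a height two prime $P$ with $P^{(3)}\not\subset P^2$?
\end{Question}

\end{document}
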